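\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}

\title[The fractional Lane-Emden equation in symmetric domains]{Uniqueness and non-uniqueness for the fractional Lane-Emden equation in symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fractional Lane-Emden equation with a subcritical integer exponent has exactly one positive solution in every bounded, convex, centrally symmetric domain. The proof represents solutions as Gibbs measures on a tree and compares them through the Gaussian (B)-inequality. We also disprove the conjecture that uniqueness holds in domains which are symmetric and convex in each coordinate direction. It fails even for least-energy solutions, in every dimension $N\ge6$ and for every order $s\in(0,1]$, the Laplacian included.
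\end{abstract}

\maketitle

\section{Introduction}

Given a bounded domain $\Omega\subset\R^N$, $N\ge2$, we consider positive solutions of
\begin{equation}\label{eq:main}
\left\{\begin{array}{rcll}(-\Delta)^su+\lambda u&=&u^p&\text{in }\Omega,\\ u&=&0&\text{in }\R^N\setminus\Omega,\end{array}\right.
\end{equation}
where $s\in(0,1)$, $\lambda\ge0$ and $1<p<\frac{N+2s}{N-2s}$. The case $\lambda=0$ is the \emph{fractional Lane-Emden equation}. Minimization always produces a positive solution, and the question is for which domains it is the only one.

For $s=1$ and $\lambda=0$, two classes of domains have been studied since the work of Dancer \cite{Da}. The first consists of the convex domains. In the plane, Lin \cite{Lin} proved that least-energy solutions are unique, and this was recently extended to all positive solutions in \cite{BCDT,CLPZZ}. The second consists of the \emph{Gidas-Ni-Nirenberg (GNN) domains}, which are symmetric about each hyperplane $\{x_i=0\}$ and convex in each direction $x_i$. There uniqueness holds if $N=2$ \cite{Da,DGP}, or if $p$ is almost critical \cite{Gr}.

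For $s<1$, DelaTorre and Parini \cite{DP} proved that least-energy solutions are unique when $\Omega$ is a ball and $\lambda=0$. Fall and Weth obtained this for all $\lambda\ge0$ \cite{FW2}, and treated all positive solutions in an interval when $\lambda=0$ \cite{FW1}. To our knowledge, the results for other domains are all perturbative: $p$ or $s$ is close to $1$ in \cite{DIS1}, the domain is large and $\lambda>0$ in \cite{DIS2}, and $p$ is almost critical in \cite{DMIS}. The paper \cite{DP} ends by asking whether uniqueness holds in convex domains, or in other classes of domains. De Marchis, Ianni and Salda\~na \cite[Section 1]{DMIS} conjecture that it holds in GNN domains for all subcritical $p$.

Our first result concerns convex domains. We call $\Omega$ \emph{centred} if the origin is the only point fixed by every $A\in O(N)$ with $A\Omega=\Omega$. Examples are all domains with $\Omega=-\Omega$, regular polygons and regular simplices.

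\begin{thm}\label{thm:unique}
Let $\Omega\subset\R^N$ be a bounded, convex, centred domain, let $s\in(0,1)$ and $\lambda\ge0$, and let $p$ be an integer with $2\le p<\frac{N+2s}{N-2s}$. Then \eqref{eq:main} has exactly one positive solution.
\end{thm}

Nothing is assumed about the smoothness of $\partial\Omega$, or about the energy, Morse index or symmetry of the solutions. Our second result shows that the conjecture of \cite{DMIS} is false for every $s$, and that Dancer's theorem for planar GNN domains does not extend to all dimensions.

\begin{thm}\label{thm:nonunique}
Let $s\in(0,1]$, $\lambda=0$ and $N>\min\{5,3+4s\}$. There is $p_0>1$ such that, for every $p\in(1,p_0)$, problem \eqref{eq:main} has at least two positive least-energy solutions in some smooth, bounded GNN domain of $\R^N$.
\end{thm}

The planar proofs for $s=1$ rely on two-dimensional topology, and the proofs for the ball rely on radial symmetry. Neither is available in Theorem \ref{thm:unique}. We start instead from the integral equation $u=G(u^p)$. For integer $p$, this is the consistency equation of a Markov field on the $(p+1)$-regular tree; see \cite{Za} for this correspondence, and \cite{LZ} for related uniqueness results. The Green function is not log-concave. However, it is a limit of mixtures of log-concave kernels, in which the logarithms of the variances of the jumps have a log-concave law. The (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM} gives convexity in exactly these variables; it was applied to Gaussian mixtures in this way in \cite{ENT}. We turn convexity into uniqueness by a coupling argument in the spirit of Funaki and Spohn \cite{FS}. The main difficulty is that the stable process jumps infinitely often, so all estimates must be uniform in the number of jumps.

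The domain in Theorem \ref{thm:nonunique} is a wide slab with a bulge at its centre. As the bulge grows, the least-energy solution passes from a spread-out state to a localized one, and we show that it cannot do so continuously. The underlying linear phenomenon is that threshold states are square integrable in high dimension \cite{KS}.

Theorem \ref{thm:unique} covers the quadratic equation for $s>N/6$ and the cubic one for $s>N/4$, which are their full subcritical ranges. It does not cover non-integer exponents, so the two theorems concern different values of $p$.

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:green} approximates the Green function, and Section \ref{sec:tree} develops the tools on the tree. The theorems are proved in Sections \ref{sec:unique} and \ref{sec:non}, and Section \ref{sec:final} lists what remains open.

\section{Notations and preliminary results}\label{sec:prelim}

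\subsection{Functional setting}
The operator $(-\Delta)^s$ has symbol $|\xi|^{2s}$ and quadratic form $\mathcal E$, and $H^s_0(\Omega)$ is the space of functions in $H^s(\R^N)$ vanishing outside $\Omega$. Solutions are weak solutions in this space; they are bounded, because $p$ is subcritical. \emph{Least-energy solutions} are those which minimize $(\mathcal E(u)+\lambda\|u\|_2^2)/\|u\|_{p+1}^2$. A positive one exists by compactness and the maximum principle.

Until the end of Section \ref{sec:unique} we make the assumptions of Theorem \ref{thm:unique}, and $d$ is the diameter of $\Omega$. If $W$ is the stable process generated by $-(-\Delta)^s$, started at $0$, then a positive solution satisfies $u=G(u^p)$, where
\[Gg(y)=\int_0^\infty e^{-\lambda T}\,\E\big[g(y+W_T);\ y+W_t\in\Omega\text{ for all }t\le T\big]\,dT.\]
The kernel of $G$ is symmetric and positive in $\Omega\times\Omega$. By \cite[Proposition 1.1]{RS}, which applies to Lipschitz domains with an exterior ball condition, $u\in C^s(\R^N)$. Rescaling and iterating the interior estimates of \cite[Section 2]{RS} gives $|\nabla u|\le C\operatorname{dist}(\cdot,\partial\Omega)^{s-1}$. Hence
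\begin{equation}\label{eq:W11}u,\ u^p\in W^{1,1}(\R^N).\end{equation}

A function or measure on $(\R^N)^k$ is called \emph{symmetric} if it is invariant under the diagonal action of $\{A\in O(N):A\Omega=\Omega\}$. Every orbit of this action has barycentre $0$. Therefore $0\in\Omega$, symmetric measures have mean zero, and symmetric log-concave functions are nonincreasing along rays from $0$.

\subsection{Log-concave measures}
We write $\gamma_t$ for the centred Gaussian density on $\R^N$ with covariance $tI$. We use freely Pr\'ekopa's theorem, that marginals of log-concave functions are log-concave. The first lemma is the key step of \cite{CFM}.

\begin{lem}\label{lem:cfm}
Let $\mu$ be a probability measure with a log-concave density with respect to the standard Gaussian measure of an affine subspace of $\R^k$. For $F\in C^1(\R^k)$ with polynomially bounded gradient,
\[\operatorname{Var}_\mu F\le\tfrac12\E_\mu|\nabla F|^2+\tfrac12|\E_\mu\nabla F|^2\le\E_\mu|\nabla F|^2.\]
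\end{lem}
\begin{proof}
By restriction and approximation we may take $\mu=e^{-H}dx$, with $H$ smooth and $D^2H\ge I$. Then $\operatorname{Var}F\le\E|\nabla F|^2$ by the Brascamp-Lieb inequality. Let $L=\Delta-\nabla H\cdot\nabla$, $\phi\in C_c^\infty$ and $c=\E\nabla\phi$. Bochner's formula, and the last inequality applied to $\nabla\phi$, give
\[\E(L\phi)^2\ge\E|D^2\phi|^2+\E|\nabla\phi|^2\ge2\E|\nabla\phi-c|^2+|c|^2.\]
Thus $\operatorname{Var}F=\sup_\phi\big(2\E\nabla F\cdot\nabla\phi-\E(L\phi)^2\big)\le\frac12\E|\nabla F-\E\nabla F|^2+|\E\nabla F|^2$.
\end{proof}

Let $\mathcal W_2$ be the quadratic Wasserstein distance. The next proof follows the method of \cite{OV}.

\begin{lem}\label{lem:transport}
Let $\nu$ be a probability measure with a smooth, positive, log-concave density and Poincar\'e constant $C_P$. For every probability measure $h\nu$,
\[\mathcal W_2^2(h\nu,\nu)\le C\Big(1+\int h\log_+^2h\,d\nu\Big),\qquad C=C(C_P).\]
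\end{lem}
\begin{proof}
Suppose first that $h\le M$, with $M\ge e$. Let $h_t$ be the evolution of $h$ under the diffusion semigroup of $\nu$. Its entropy satisfies $\operatorname{Ent}h_t\le\min\{\log M,Me^{-2t/C_P}\}$, and $\mathcal W_2^2(h_a\nu,h_b\nu)\le(b-a)(\operatorname{Ent}h_a-\operatorname{Ent}h_b)$ for $a<b$. Using this on $[0,\frac{C_P}2\log M]$ and on the subsequent unit intervals, we get $\mathcal W_2(h\nu,\nu)\le C\log M$.

In general, split $h\nu$ over the sets $\{h\le1\}$ and $\{e^{j-1}<h\le e^j\}$, $j\ge1$, and let $m_j$ be the masses of the pieces. By convexity, $\mathcal W_2^2(h\nu,\nu)\le C\sum m_j(1+j+|\log m_j|)^2$. Finally, $m_j\log^2m_j\le j^2m_j+Ce^{-j/2}$.
\end{proof}

\begin{lem}\label{lem:ball}
For finitely many independent standard Gaussian vectors $z_i$ in $\R^N$, $t_i>0$ and $0<r\le1$,
\[\PP\Big(\max_j\Big|\sum_{i\le j}\sqrt{t_i}z_i\Big|<r\Big)\ge\exp\Big(-C_Nr^{-2}\sum_i\log(1+t_i)\Big).\]
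\end{lem}
\begin{proof}
In one dimension, let $\varphi(x)=\cos(\pi x/2)1_{|x|<1}$. Comparison with the Dirichlet heat kernel gives $\gamma_t*\varphi\ge e^{-\pi^2t/8}\varphi$. Also $\gamma_t*\varphi\ge ct^{-1/2}\varphi$ for $t\ge1$. Hence $\gamma_t*\varphi\ge(1+t)^{-C}\varphi$ for all $t$. Iterate this in each coordinate, rescale, and use $\log(1+at)\le a\log(1+t)$ for $a\ge1$.
\end{proof}

\section{Log-concave approximation of the Green function}\label{sec:green}

\subsection{The approximating kernels}
Let $(\tau_j,\Gamma_j,Z_j)$ be a Poisson process on $[0,1]\times(0,\infty)\times\R^N$ with intensity $d\tau\,d\Gamma\,\gamma_1(Z)dZ$. A computation of the L\'evy measure shows that, for a suitable $c_s>0$, we may take
\[W_t=\sum_{\tau_j\le t}(c_s\Gamma_j^{-1/s})^{1/2}Z_j,\qquad0\le t\le1.\]
Up to a linear change of time, the process on $[0,T]$ is $T^{1/2s}W$.

Let $n$ be a power of $2$. In the $i$-th dyadic interval of length $1/n$, keep only the point with the smallest $\Gamma_j$, and call this value $e^{\sigma_i}$. This defines a process $W^n$ with $n$ jumps. Let $G_n$ be the operator obtained from $G$ by using $T^{1/2s}W^n$ in place of $T^{1/2s}W$. The law $\nu$ of $\sigma=(\sigma_1,\dots,\sigma_n)$ is a product of translates of the law $\exp(t-e^t)dt$, so its Poincar\'e constant does not depend on $n$. With $T=e^\theta$ and $\omega=(\theta,\sigma)\in\R^{n+1}$, set
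\[Q(d\omega)=e^{\theta-\lambda e^\theta}d\theta\,\nu(d\sigma)=e^{-H_0(\omega)}d\omega.\]
The function $H_0$ is smooth and \emph{convex}.

We add a Gaussian step of variance $\eps\in(0,1)$ at both ends, and put
\begin{gather*}
t_0=t_{n+1}=\eps,\qquad t_i=c_se^{(\theta-\sigma_i)/s}\quad(1\le i\le n),\\
S=\sum_{i=0}^{n+1}t_i,\qquad\Lambda=1+\sum_{i=0}^{n+1}\log(1+t_i).
\end{gather*}
A \emph{path} is a sequence $y=(y_0,\dots,y_{n+2})$ in $\R^N$ with $y_1,\dots,y_{n+1}\in\Omega$. Its endpoints are $X=(y_0,y_{n+2})$, and its normalized steps are $z_i=(y_{i+1}-y_i)/\sqrt{t_i}$. Define a measure on pairs $(\omega,y)$ and a kernel on $\R^{2N}$ by
\[\mathbf m=Q(d\omega)\prod_i\gamma_{t_i}(y_{i+1}-y_i)\,dy,\qquad k_\omega(X)=\int_{\Omega^{n+1}}\prod_i\gamma_{t_i}(y_{i+1}-y_i)\,dy_1\cdots dy_{n+1}.\]
Then $\int k_\omega\,Q(d\omega)$ is the kernel of the self-adjoint operator $\mathcal Kg=\gamma_\eps*G_n(\gamma_\eps*g)$. We also write $\bar k_\theta=\int k_\omega\,\nu(d\sigma)$. Unless stated otherwise, constants and tightness statements are uniform in $\eps$ and in $n\ge n_0$, where $n_0$ is a large fixed power of $2$.

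\begin{lem}\label{lem:approx}
\textup{(i)} The operators $G_n$ are uniformly bounded on $L^1(\Omega)$ and $L^\infty(\Omega)$, and $G_n\to G$ strongly in $L^1(\Omega)$.

\textup{(ii)} We have $\int\bar k_\theta\,dX\le C(1+e^\theta)^{-4}$. The functions $\theta$, $\Lambda$, $\log S$, $z_0$ and $z_{n+1}$ are bounded in $L^6(\mathbf m)$, and $\sum t_i^\beta$ is tight under $\mathbf m$ for $s<\beta<1$. For fixed $n$, the functions $\sigma_i$, $e^{\sigma_i}$, $e^\theta$ and $|z_i|^2$ belong to $L^2(\mathbf m)$.
\end{lem}
\begin{proof}
Every jump of $W^{n_0}$ is a jump of $W^n$. So $y+T^{1/2s}W^n$ can stay in $\Omega$ only on the event $A_T$ that the $n_0$ independent jumps of $T^{1/2s}W^{n_0}$ have length at most $d$, and $\PP(A_T)\le C(1+T)^{-n_0N/2s}$. This bounds $\int\bar k_\theta\,dX$ and the norm of $G_n$ on $L^\infty$. The bound on $L^1$ follows by duality.

Each Poisson point is kept for large $n$, and $\sum\Gamma_j^{-1/s}<\infty$ almost surely. By Kolmogorov's inequality, $W^n\to W$ uniformly in probability. If $y\in\Omega$ and $\mathsf g$ is the gauge of $\Omega-y$, then $y+T^{1/2s}W$ stays in $\Omega$ when $T^{1/2s}\sup_t\mathsf g(W_t)<1$, and leaves $\Omega$ when this quantity exceeds $1$. Equality holds for at most one $T$. By dominated convergence, $G_ng\to Gg$ pointwise for bounded continuous $g$, and (i) follows by density.

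The measure $\mathbf m$ is dominated by the image of $1_\Omega(y_1)dy_1\,dT\,1_{A_T}d\PP$, with $z_0$ and $z_{n+1}$ independent standard Gaussians. Moreover,
\begin{gather*}
\Lambda\le C(1+T)^{1/s}\Big(1+\sum_j\log(1+\Gamma_j^{-1/s})\Big),\qquad\sum_it_i^\beta\le2+CT^{\beta/s}\sum_j\Gamma_j^{-\beta/s},\\
c_s(T/\min_j\Gamma_j)^{1/s}\le S\le e^\Lambda.
\end{gather*}
The first series has moments of all orders, and the second converges almost surely. The Cauchy-Schwarz inequality for fixed $T$ gives (ii), if $n_0$ is large.
\end{proof}

\subsection{Uniform estimates}
For $X=(x,\bar x)$, let $e^{g(X,r)}$ be the probability that the Gaussian bridge from $x$ to $\bar x$, with step variances $t_i$, has all its intermediate points in $r\Omega$. The function $g$ is smooth, nonpositive and jointly concave. By Lemma \ref{lem:ball},
\begin{equation}\label{eq:g}
k_\omega(X)=\gamma_S(x-\bar x)e^{g(X,1)},\qquad-g(0,r)\le Cr^{-2}\Lambda\quad(0<r\le1).
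\end{equation}
In particular $k_\omega$ is symmetric and log-concave.

\begin{lem}\label{lem:local}
Let $K\subset\Omega$ be compact and $M^{-1}\le S\le M$. Then $\log k_\omega$ is bounded and Lipschitz on $K\times K$, with constants depending only on $\Omega$, $K$ and $M$.
\end{lem}
\begin{proof}
The upper bound follows from $g\le0$. The lower bound follows from Lemma \ref{lem:ball}, by keeping the bridge close to the segment $[x,\bar x]$. These bounds on a slightly larger set, together with concavity, give the Lipschitz bound.
\end{proof}

Conditioning $\mathbf m$ on $(\omega,X)$, set $b_i(\omega,X)=\E[|z_i|^2\mid\omega,X]-N$ for $0\le i\le n+1$. The next estimate is what allows us to let $n\to\infty$.

\begin{prop}\label{prop:score}
Fix $\omega$, and let $X$ be a random point of $\R^{2N}$ such that
\begin{equation}\label{eq:dil}
\E\big[k_\omega(cX)/k_\omega(X)\big]\le c^{-2N}\qquad\text{for all }0<c<1.
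\end{equation}
Then $\E|b|_{\ell^1}^{3/2}+\E|b|_{\ell^2}^3\le C\Lambda^3$. Condition \eqref{eq:dil} holds if the density of $X$ is $k_\omega$ times a function which is nonincreasing along rays.
\end{prop}
\begin{proof}
The last claim follows by a change of variables. The function $Y=\log(k_\omega(0)/k_\omega)$ is convex and nonnegative, and $D=X\cdot\nabla Y\ge0$. Taking $c=\frac12$ and $c\to1$ in \eqref{eq:dil}, we find
\begin{equation}\label{eq:YD}\E e^{Y/2}\le4^N,\qquad\E D\le2N.\end{equation}

Fix $X$, and let $m=(m_i)$ be the conditional mean of $z$. By Lemma \ref{lem:cfm} the conditional covariance is at most $I$. Hence $b_i=|m_i|^2-c_i$ with $0\le c_i\le N$, and
\begin{equation}\label{eq:bnorm}
|b|_{\ell^1}\le|m|^2+\sum c_i,\qquad|b|_{\ell^2}\le|m|^2+\Big(N\sum c_i\Big)^{1/2}.
\end{equation}
For the unconstrained bridge, $z$ is a standard Gaussian vector in an affine subspace at distance $|x-\bar x|/\sqrt S$ from the origin. The constrained law has entropy $-g(X,1)$ relative to it, so the squared distance between the two means is at most $-2g(X,1)$. Thus
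\begin{equation}\label{eq:mean}
|m|^2\le|x-\bar x|^2/S-2g(X,1)=2Y-2g(0,1)\le2Y+C\Lambda.
\end{equation}

Next, multiply all the $t_i$ by $c^2$. This turns $g(X,1)$ into $g(X/c,1/c)$. Differentiating $\log k_\omega$ at $c=1$ gives
\[\sum b_i=-N+|x-\bar x|^2/S-R,\qquad R=\frac d{dc}g(cX,c)\Big|_{c=1}.\]
Therefore $\sum c_i\le|m|^2+N+R$. Since $-X\cdot\nabla_Xg(X,1)\le D$, the concavity of $g$ yields $g(0,r)\le g(X,1)-(1-r)R+rD$. Choosing $r=\frac12(1+D)^{-1/3}$ and using \eqref{eq:g}, we obtain $R\le C\Lambda(1+D)^{2/3}$. The result now follows from \eqref{eq:YD}--\eqref{eq:mean}.
\end{proof}

\section{Gibbs measures on the tree}\label{sec:tree}

In this section $n$ and $\eps$ are fixed. Let $\F$ be the free group on $g_1,\dots,g_p$, and let $g_0=1$. Joining $(g,0)$ to $(gg_j,1)$ by an edge, for $g\in\F$ and $0\le j\le p$, makes $\F\times\{0,1\}$ a $(p+1)$-regular tree. Each edge $e$ goes from an \emph{even} vertex $e^-$ to an \emph{odd} vertex $e^+$. The group acts freely on the left. The $p+1$ edges at $(1,0)$ form a set $E_0$ of representatives of the edge orbits, and every vertex meets exactly one edge of each orbit. A random field on the tree is \emph{invariant} if its law is $\F$-invariant.

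A \emph{configuration} $y$ consists of a point $x_v\in\R^N$ for each vertex, and a path $y_e$ with endpoints $X_e=(x_{e^-},x_{e^+})$ for each edge. Let $\omega=(\omega_e)$ be a family of labels in $\R^{n+1}$, and let $w>0$ be a function on $\R^N$. A random configuration is \emph{Gibbs for} $(\omega,w)$ if the conditional density of any finite set of its points, given the others, is proportional to the product of those factors $w(x_v)$ and $\gamma_{t_{e,i}}(y_{e,i+1}-y_{e,i})$ which involve them. Intermediate points are always restricted to $\Omega$. Integrating them out replaces each edge by the factor $k_{\omega_e}(X_e)$.

\subsection{Optimal couplings}

\begin{lem}\label{lem:coupling}
Let $(A,Y,A',Y')$ be an invariant field, where $Y$ and $Y'$ are $\R^k$-valued and indexed by finitely many orbits, with set of representatives $I_0$. Suppose that, given $A$, the $Y_\iota$ are independent with densities proportional to $e^{-H_\iota}$. Here $H_\iota$ depends equivariantly on $A$, is smooth, and has Hessian bounded below, and $Y_\iota,\nabla H_\iota(Y_\iota)\in L^2$. Suppose the same for $(A',Y')$. If $\sum_{I_0}\E|Y_\iota-Y'_\iota|^2$ is minimal among the invariant couplings of $(A,Y)$ and $(A',Y')$ with the given law of $(A,A')$, then
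\[\sum_{\iota\in I_0}\E\big\langle Y_\iota-Y'_\iota,\nabla H_\iota(Y_\iota)-\nabla H'_\iota(Y'_\iota)\big\rangle\le0.\]
\end{lem}
\begin{proof}
Keep $A$ and $A'$ fixed, and solve $dY_\iota=-\nabla H_\iota(Y_\iota)dt+\sqrt2\,dB_\iota$ with independent Brownian motions $B_\iota$. Do the same for $Y'_\iota$, with the same $B_\iota$. At each time we obtain an admissible coupling, so the cost is at least its initial value. The time derivative of $|Y_\iota-Y_\iota'|^2$ is $-2$ times the scalar product in the statement. This product is continuous in time. It is also uniformly integrable, because each of its four terms has a fixed, square integrable law. We may therefore differentiate the cost at $t=0$.
\end{proof}

\subsection{A (B)-inequality on the tree}

\begin{prop}\label{prop:B}
Let $\Xi=(\omega_e,\omega'_e)_e$ be an invariant field of square integrable labels, and let $a_{e,i}=\log(t'_{e,i}/t_{e,i})$. There is an invariant field $(\Xi,\tilde y,\tilde y')$ with the following properties.

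\textup{(a)} Given $\Xi$, the configuration $\tilde y$ is Gibbs for $(\omega,1)$, and on each edge $\E[\tilde z_e\otimes\tilde z_e\mid\Xi]\le I$, $\E[|\tilde z_{e,i}|^4\mid\Xi]\le C_N$, and $\tilde X_e$ satisfies \eqref{eq:dil}. The same holds for $\tilde y'$ and $\omega'$.

\textup{(b)} Let $\psi(\Xi,z)$ be bounded and continuous, depend on $k$ edges, and be $C^1$ in $z$ with $|\nabla_z\psi|\le L$. Then
\[|\E\psi(\Xi,\tilde z)-\E\psi(\Xi,\tilde z')|^2\le\tfrac14kL^2\mathcal J,\qquad\mathcal J:=\sum_{e\in E_0}\sum_i\E\big[a_{e,i}(|\tilde z_{e,i}|^2-|\tilde z'_{e,i}|^2)\big]\ge0.\]
\end{prop}
\begin{proof}
\emph{Step 1: finite graphs.} Consider a finite regular graph whose oriented edges carry labels $(\omega_e,\omega_e')$. For $0\le r\le1$, let $\E_r$ be the expectation under the Gibbs measure with $w=1$ and variances $t_{e,i}e^{ra_{e,i}}$. Let $z$ be the vector of all steps, normalized with these variances. Its law is symmetric. After integrating out the translations of each component of the graph, we see that it satisfies the hypothesis of Lemma \ref{lem:cfm}. This gives the moment bounds in (a). The density of $X_e$ is the kernel of $e$ times a symmetric log-concave function, which gives \eqref{eq:dil}.

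Symmetric functions $\Psi$ satisfy $\E_r\nabla\Psi=0$. By Lemma \ref{lem:cfm}, the form
\[\mathcal D_r(F,\Psi)=\tfrac12\E_r[\nabla F\cdot\nabla\Psi]-\operatorname{Cov}_r(F,\Psi)\]
is therefore positive semidefinite on them. Take $F(z)=\frac12\sum a_{e,i}|z_{e,i}|^2$. For a fixed configuration we have $\partial_rz=-\frac12\nabla F$, and the $r$-derivative of the logarithm of the density is $F-\E_rF$. Hence $\frac d{dr}\E_r\Psi=-\mathcal D_r(F,\Psi)$. We apply this to $\Psi$ and to $F$ itself. The Cauchy-Schwarz inequality gives $\E_0F\ge\E_1F$ and
\begin{equation}\label{eq:finiteB}
|\E_0\Psi-\E_1\Psi|^2\le\tfrac12\|\nabla\Psi\|_\infty^2(\E_0F-\E_1F).
\end{equation}
This extends to nonsymmetric $\Psi$ by averaging over the symmetry group.

\emph{Step 2: approximation of $\Xi$.} We use the density of periodic measures for free groups \cite{Bo}, and recall a proof. Let $\Xi^1,\Xi^2,\dots$ be a typical sequence of independent copies of $\Xi$. Let $\Xi\cdot g$ denote the field $e\mapsto\Xi_{ge}$, and fix a bounded metric for the product topology. The empirical laws of $(\Xi^l)_{l\le M}$ and of $(\Xi^l\cdot g_j)_{l\le M}$ have the same limit. So there are permutations $l\mapsto l\cdot g_j$ of $\{1,\dots,M\}$ such that the average distance from $\Xi^{l\cdot g_j}$ to $\Xi^l\cdot g_j$ tends to $0$. They define a right action of $\F$. By tightness and continuity, the same approximation holds for each $g\in\F$.

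Since $\F$ is residually finite, it has a finite quotient in which no nontrivial reduced word of length at most $M$ becomes trivial. Let $\mathcal X_M$ be the product of $\{1,\dots,M\}$ with this quotient, with the diagonal action; for $l\in\mathcal X_M$, the field $\Xi^l$ is given by the first coordinate. Join $(l,0)$ to $(l\cdot g_j,1)$, and label this edge with the value of $\Xi^l$ on the $j$-th edge of $E_0$. For $l$ uniform in $\mathcal X_M$, pull the labels back to the tree by $g\mapsto l\cdot g$. The resulting invariant fields converge in law to $\Xi$, with bounded second moments. The covering maps are injective on balls whose radii tend to infinity.

\emph{Step 3: passage to the limit.} Pull back also independent samples of the Gibbs measures of Step 1 for $r=0$ and $r=1$. By tightness, a subsequence converges in law to an invariant field $(\Xi,\tilde y,\tilde y')$. The conditional laws in the Gibbs property depend continuously on finitely many labels and points, so this property passes to the limit. The inequalities in (a) pass to the limit by Fatou's lemma, after multiplication by nonnegative, bounded, continuous functions of $\Xi$.

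For (b), let $\Psi$ be the sum over $l\in\mathcal X_M$ of $\psi$, evaluated on the pull-back at $l$. Each edge occurs in at most $k$ terms, so $|\nabla\Psi|^2\le kL^2|\mathcal X_M|$. Divide \eqref{eq:finiteB} by $|\mathcal X_M|^2$ and let $M\to\infty$. The right-hand side converges because the products $a_{e,i}|z_{e,i}|^2$ are bounded in $L^2$.
\end{proof}

\section{Uniqueness in convex domains}\label{sec:unique}

\subsection{The field associated with a solution}
Let $u$ be a positive solution of \eqref{eq:main}. Set
\[u_\eps=\gamma_\eps*u,\qquad f=u_\eps^p,\qquad V=\mathcal Kf,\qquad w=(u_\eps/V)^p.\]
By Lemma \ref{lem:approx}, we can take $n=n(\eps)\to\infty$ so large that $\|(G_n-G)(\gamma_\eps*f)\|_1\le\eps^N$. All limits below are as $\eps\to0$.

\begin{lem}\label{lem:field}
There is an invariant field $(\omega,y)$ with the following properties.

\textup{(i)} Given $\omega$, the configuration $y$ is Gibbs for $(\omega,w)$. The labels $\omega_e$ are independent given $y$, and also given $(x_v)$, with the corresponding conditional laws of $\mathbf m$. The law of $(\omega_e,y_e)$ is at most $C\mathbf m$.

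\textup{(ii)} We have $w\to1$ locally uniformly in $\Omega$, $|\nabla\log w|\le C/\eps$, $|D^2\log w|\le C/\eps^2$, and $\E|\nabla\log w(x_v)|\to0$.

\textup{(iii)} Along any ray $v_0,v_1,\dots$ of the tree, $(x_{v_j})_j$ converges in law to a stationary Markov chain in $\Omega$. Its marginal density is proportional to $u^{p+1}$, and its trajectory is almost surely dense in $\Omega$.
\end{lem}
\begin{proof}
On a finite subtree, take as density the product of the densities of $\mathbf m$ over the edges, multiplied by
\[\Big(\int fV\Big)^{-1}\prod_vf(x_v)V(x_v)^{1-\deg v},\]
where the degree is taken in the subtree. Since $\mathcal Kf=V$, these probability laws are consistent. A vertex of degree $p+1$ carries the factor $w$. This proves (i), once we know that $\int fV$ is bounded below.

For $h\in W^{1,1}(\R^N)$ one has $\|\gamma_\eps*h-h\|_1=o(\sqrt\eps)$, by density of smooth functions and evenness of $\gamma_\eps$. Hence, by \eqref{eq:W11}, the function $U=G_n(\gamma_\eps*f)$ satisfies $\|U-u\|_1=o(\sqrt\eps)$. Moreover $V=\gamma_\eps*U\to u$ uniformly, by the choice of $n$ and the uniform continuity of $u$. Thus $fV\to u^{p+1}$ in $L^1$, and $w\to1$ locally uniformly. Since $\|\nabla\gamma_\eps\|_1=C\eps^{-1/2}$,
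\[\int fV|\nabla\log w|=p\int u_\eps^{p-1}|V\nabla u_\eps-u_\eps\nabla V|\le C\eps^{-1/2}\|U-u\|_1\to0.\]
The pointwise bounds in (ii) hold because $u_\eps$ and $V$ are convolutions of $\gamma_\eps$ with positive measures on $\Omega$.

Along a ray, $(x_{v_j})$ is a Markov chain with transition operator $h\mapsto\mathcal K(fh)/V$. If the $h_\eps$ are uniformly bounded and converge to $h$ in measure on $\Omega$, then $\mathcal K(fh_\eps)/V\to G(u^ph)/u$ in the same sense, by Lemma \ref{lem:approx}. By induction, the finite-dimensional laws converge. The limit chain has a positive transition density, so it is ergodic and its trajectory is dense.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}
Let $u$ and $u'$ be positive solutions, and let $(\omega,y)$ and $(\omega',y')$ be their fields, built with the same $n(\eps)$. By Lemmas \ref{lem:approx} and \ref{lem:field}, $\log S_e$ and $\log S'_e$ are tight.

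\medskip
\textbf{Step 1: coupling the labels.} By weak compactness, there is an invariant coupling $\Xi=(\omega,\omega')$ which minimizes $\sum_{E_0}\E|\omega_e-\omega'_e|^2$. We claim that
\begin{equation}\label{eq:cost}\E|\omega_e-\omega_e'|^2\le C.\end{equation}
Given all the $x_v$ and $\theta_e$, the vectors $\sigma_e$ are independent with laws $h_e\nu$, where $h_e=k_{\omega_e}(X_e)/\bar k_{\theta_e}(X_e)$. Take $(x,\theta)$ and $(x',\theta')$ independent, and couple $h_e\nu$ with $h_e'\nu$ optimally, independently on each edge. By Lemma \ref{lem:transport}, it suffices to bound $\E\log_+^2h_e$. For the numerator, we use $k_\omega\le S^{-N/2}$ and Lemma \ref{lem:approx}. For the denominator, the inequality $t\log_+^2(1/t)\le C\sqrt t$ gives
\[\E\log_+^2\frac1{\bar k_{\theta_e}(X_e)}\le C\int e^\theta\!\int f(x)f(\bar x)\,\bar k_\theta^{1/2}\,dX\,d\theta\le C\|f\|_2^2\int\frac{e^\theta\,d\theta}{(1+e^\theta)^2}\le C.\]
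This proves \eqref{eq:cost}.

Given $\Xi$, sample $y$ and $y'$ independently from their conditional laws given $\omega$ and $\omega'$, respectively. We apply Lemma \ref{lem:coupling} with $A=y$, $Y=\omega$ and
\[H_e=H_0+\sum_{i=1}^n\Big(\frac N2\log t_i+\frac{|y_{e,i+1}-y_{e,i}|^2}{2t_i}\Big).\]
This function is convex, because $\log t_i$ is affine in the label. The required integrability is in Lemma \ref{lem:approx}. The derivative of the sum with respect to $\log t_i$ is $\frac12(N-|z_{e,i}|^2)$, and the contribution of $H_0$ is nonnegative by convexity. We obtain
\begin{equation}\label{eq:first}
\sum_{e\in E_0}\sum_i\E\big[a_{e,i}(|z_{e,i}|^2-|z'_{e,i}|^2)\big]\le0.
\end{equation}
Let $\tilde y$, $\tilde y'$ and $\mathcal J\ge0$ be given by Proposition \ref{prop:B}. The next two steps show that $\mathcal J$ differs from the left-hand side of \eqref{eq:first} by $o(1)$.

\medskip
\textbf{Step 2: coupling the vertices.} Consider the invariant couplings of $(\Xi,x)$ and $(\Xi,\tilde x)$ in which the two copies of $\Xi$ coincide. Put $\delta_v=\tilde x_v-x_v$, and choose a coupling which minimizes $\E|\delta_{(1,0)}|^2+\E|\delta_{(1,1)}|^2$. We claim that
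\begin{equation}\label{eq:delta}\delta_v\to0\quad\text{in probability}.\end{equation}
Apply Lemma \ref{lem:coupling} to the even vertices, conditionally on $\Xi$ and the odd ones, and then with the parities exchanged. This is allowed by Lemma \ref{lem:field}(ii) and the bound $|\nabla\log k_\omega(X)|\le C(1+|X|)/\eps$. We add the two inequalities and use invariance to group the terms by edges. By \eqref{eq:g}, the function $-\log k_\omega(x,\bar x)-|x-\bar x|^2/(2S)$ is convex. Therefore
\[\sum_{e\in E_0}\E\frac{|\delta_{e^+}-\delta_{e^-}|^2}{S_e}\le\sum_{v\in\{(1,0),(1,1)\}}\E\big[|\delta_v|\,|\nabla\log w(x_v)|\big].\]
Each vertex is one step of variance $\eps$ away from $\Omega$. So $|\delta_v|\le d+\sqrt\eps\,\zeta\le d+1+\eps^2\zeta^4$, with $\zeta\geq0$ bounded in $L^4$. By Lemma \ref{lem:field}(ii), the right-hand side tends to $0$. Hence $\delta_{e^+}-\delta_{e^-}\to0$ in probability, for every edge.

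Take a ray $(v_j)$ starting at $v$, and any subsequential limit in law $((x_j)_j,\delta)$ of $((x_{v_j})_j,\delta_v)$. Then $x_j+\delta\in\overline\Omega$ for all $j$. Since $(x_j)$ is dense in $\Omega$, we get $\overline\Omega+\delta\subset\overline\Omega$, so $\delta=0$. This proves \eqref{eq:delta}. The same argument applies to $x'$ and $\tilde x'$.

\medskip
\textbf{Step 3: $\mathcal J\to0$.} Fix $e$, and work in the coupling of Step 2. Let $\pi$ be the conditional density of $X_e$ given $\Xi$ and the other $x_v$. Define $\tilde\pi$ in the same way from $\tilde x$. Up to normalization, $\pi/\tilde\pi$ is the product of $w(x)w(\bar x)$ and of $2p$ ratios of kernels, one for each adjacent edge. In each ratio the outer endpoint is $x_v$ in the numerator and $\tilde x_v$ in the denominator.

Let $K\subset\Omega$ be compact. By \eqref{eq:delta} and Lemmas \ref{lem:local} and \ref{lem:field}, the oscillation of $\log(\pi/\tilde\pi)$ on $K\times K$ tends to $0$ in probability. The expected masses of $\pi$ and $\tilde\pi$ outside $K\times K$ are, in the limit, arbitrarily small when $K$ is large. It follows that $\E\|\pi-\tilde\pi\|_1\to0$.

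Let $\Phi(X)=\sum_ia_{e,i}b_i(\omega_e,X)$. Then
\[s|\Phi|\le|\theta_e-\theta_e'|\,|b|_{\ell^1}+|\sigma_e-\sigma_e'|\,|b|_{\ell^2}.\]
Proposition \ref{prop:score} applies to $\tilde X_e$ by Proposition \ref{prop:B}(a). It also applies under $\mathbf m$, which dominates the law of $(\omega_e,X_e)$ up to a constant. Together with Lemma \ref{lem:approx}, \eqref{eq:cost} and H\"older's inequality, it shows that $\Phi(X_e)$ and $\Phi(\tilde X_e)$ are bounded in $L^{6/5}$. Consequently
\[\Big|\sum_i\E[a_{e,i}|z_{e,i}|^2]-\sum_i\E[a_{e,i}|\tilde z_{e,i}|^2]\Big|=\Big|\E\int\Phi\,(\pi-\tilde\pi)\,dX\Big|\le C\big(\E\|\pi-\tilde\pi\|_1\big)^{1/6}\to0.\]
The same holds for the primed fields, so \eqref{eq:first} gives $\mathcal J\to0$.

Now define
\[\xi_e=\tilde x_{e^+}-\tilde x_{e^-}=\sum_i\sqrt{t_{e,i}}\,\tilde z_{e,i},\qquad\xi_e'=\tilde x'_{e^+}-\tilde x'_{e^-},\qquad\hat\xi_e=\sum_i\sqrt{t_{e,i}}\,\tilde z'_{e,i}.\]
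The map $z\mapsto\sum_i\sqrt{t_{e,i}}z_i$ has Lipschitz constant $\sqrt{S_e}$. Proposition \ref{prop:B}(b), used with a continuous cutoff in the tight variables $S_e$, gives
\begin{equation}\label{eq:samelaw}
\E\phi(\xi_{e_1},\dots,\xi_{e_k})-\E\phi(\hat\xi_{e_1},\dots,\hat\xi_{e_k})\to0
\end{equation}
for every bounded $C^1$ function $\phi$ with bounded gradient. In particular,
\begin{equation}\label{eq:diam}\PP(|\hat\xi_e|>d+\eta)\to0\qquad\text{for every }\eta>0.\end{equation}

\medskip
\textbf{Step 4: the variances agree.} We fix $e$ and drop it from the notation. We claim that $\max_i|\sqrt{t_i}-\sqrt{t_i'}|\to0$ in probability. Suppose not. After possibly exchanging $u$ and $u'$, there is $\eta>0$ such that, along a subsequence, with probability at least $\eta$ some index $i$ satisfies $\sqrt{t_i}\ge\sqrt{t_i'}+\eta$. By tightness and Step 2, there are $M$ and a compact set $K\subset\Omega$ such that, with probability at least $\eta/2$, we have in addition:
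\begin{itemize}
\item $S\le M$ and $S'\le M$ on $e$;
\item on the $2p$ adjacent edges, $M^{-1}\le S'\le M$ and the outer endpoints $\tilde x'_v$ lie in $K$.
\end{itemize}
Condition on $\Xi$ and on these outer endpoints. With respect to Lebesgue measure times the standard Gaussian measure, $(\tilde x'_{e^-},\tilde z')$ has density proportional to $m_-(\tilde x'_{e^-})m_+(\tilde x'_{e^+})$ on the set where the intermediate points lie in $\Omega$. Here $m_\pm$ are the products of the adjacent kernels. The normalizing constant is at most $\|m_-\|_1\|m_+\|_\infty\le C$. By Lemma \ref{lem:local}, the density is bounded below on paths contained in any fixed compact subset of $\Omega$.

Put $\ell=2d/(\sqrt{t_i}+\sqrt{t_i'})\le2d/\eta$ and $\varrho=\eta/(2\sqrt M)$. Then $\ell\sqrt{t_i'}\le(1-\varrho)d$ and $\ell\sqrt{t_i}\ge(1+\varrho)d$. Fix a closed segment in $\Omega$ of length $(1-\varrho)d$, with initial point $x^*$ and unit direction $\mathbf e$. For small fixed $r>0$, consider the set
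\[|\tilde x'_{e^-}-x^*|<r,\qquad|\tilde z_i'-\ell\mathbf e|<r,\qquad\max_k\Big|\sum_{j\le k,\ j\ne i}\sqrt{t_j'}\,\tilde z_j'\Big|<r.\]
Its paths stay in a fixed compact subset of $\Omega$, and its reference measure is bounded below by Lemma \ref{lem:ball}. The set is preserved by changing simultaneously the signs of all $\tilde z_j'$ with $j\ne i$. So on at least half of it $|\hat\xi|\ge\sqrt{t_i}|\tilde z_i'|\ge(1+\varrho)d-r\sqrt M$. For small $r$ this contradicts \eqref{eq:diam}, and the claim follows.

For $s<\beta<1$, Lemma \ref{lem:approx} and Proposition \ref{prop:B}(a) now give
\[\E\big[|\hat\xi-\xi'|^2\mid\Xi\big]\le N\sum_i\big(\sqrt{t_i}-\sqrt{t_i'}\big)^2\le N\max_i\big|\sqrt{t_i}-\sqrt{t_i'}\big|^{2-2\beta}\sum_i\big(t_i^\beta+(t_i')^\beta\big)\to0\]
in probability. Hence \eqref{eq:samelaw} holds with $\xi'$ in place of $\hat\xi$.

\medskip
\textbf{Step 5: conclusion.} Let $(x_j)$ and $(x_j')$ be the limit chains of Lemma \ref{lem:field}(iii). By Step 4 and \eqref{eq:delta}, their sequences of increments have the same law. A dense trajectory is determined by its increments, since for every unit vector $\mathbf e$
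\[x_0\cdot\mathbf e=\sup_{x\in\Omega}x\cdot\mathbf e-\sup_j\,(x_j-x_0)\cdot\mathbf e.\]
So $x_0$ and $x_0'$ have the same law, which means that $u'=cu$ for some $c>0$. The equation gives $c^{p-1}=1$, and therefore $u'=u$. \qed

\section{Non-uniqueness in Gidas-Ni-Nirenberg domains}\label{sec:non}

This section is independent of Sections \ref{sec:green}--\ref{sec:unique}, and we reuse some letters. Let $s\in(0,1]$ and $m=N-1$, and write points as $(x,z)\in\R^m\times\R$. Set
\[\Sigma=\R^m\times(-1,1),\qquad\alpha=\min\{2,1+2s\},\qquad\kappa=\frac m{2\alpha}.\]
The assumption $N>\min\{5,3+4s\}$ means exactly that $\kappa>1$. Let $\lambda_*$ be the first Dirichlet eigenvalue of $(-\partial_z^2)^s$ in $(-1,1)$. Let $T_t$ be $e^{\lambda_*t}$ times the Dirichlet heat semigroup of $(-\Delta)^s$ in $\Sigma$. We will use that the free heat kernel at time $1$ is at most $C(1+|x|)^{-m-1}$.

\subsection{The heat semigroup in a slab}

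\begin{lem}\label{lem:slab}
For $t\ge1$ we have $\|T_t\|_{L^1\to L^1}\le C$ and $\|T_t\|_{L^1\to L^2}=\|T_t\|_{L^2\to L^\infty}\le Ct^{-\kappa}$.
\end{lem}
\begin{proof}
By the bound on the free kernel, $T_1$ maps $L^2$ and $L^\infty_xL^2_z$ into $L^\infty$. The function $T_t1$ depends only on $z$ and is bounded in $L^2(-1,1)$. This gives the first estimate, by duality.

Under the Fourier transform in $x$, the form $\mathcal E$ decomposes into the forms $\int(|\xi|^2+\zeta^2)^s|\hat g(\zeta)|^2d\zeta$ on $H^s_0(-1,1)$. Their first eigenvalue $\mu(\xi)$ is nondecreasing in $|\xi|$ and at least $|\xi|^{2s}$. For $|\xi|\le1$, the normalized first eigenfunction $g$ is nonnegative and bounded in $H^s$. By interpolation $\int g\ge c$, and hence $|\hat g|\ge c$ on $[-1,1]$. Therefore
\[\mu(\xi)-\lambda_*\ge c\int_0^1\big((|\xi|^2+\zeta^2)^s-\zeta^{2s}\big)\,d\zeta\ge c|\xi|^\alpha\qquad(|\xi|\le1).\]
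The norm of $T_t$ from $L^2$ to $L^\infty_xL^2_z$ is thus at most $C(\int e^{-2t(\mu(\xi)-\lambda_*)}d\xi)^{1/2}\le Ct^{-\kappa}$. Composing with $T_1$ completes the proof.
\end{proof}

\subsection{The domains}
Fix $r_0$ so large that the ball $B_{r_0}\subset\R^N$ has first eigenvalue less than $\lambda_*$. Let $b$ be a smooth nonincreasing function, equal to $r_0^2$ on $[0,r_0]$ and to $0$ on $[r_0+1,\infty)$. Let $\delta=p-1$ be small, $q=2+\delta$ and $R=\delta^{-1/2s}$. Let $a$ be smooth and nonincreasing, equal to $1$ on $[0,R]$, with a simple zero at $R+1$. The sets
\[\Omega_\tau=\{(x,z):z^2<a(|x|)+\tau b(|x|)\},\qquad0\le\tau\le1,\]
are smooth, bounded GNN domains. They lie in a fixed slab, and $\Omega_\tau\setminus\Sigma$ lies in a fixed compact set $K$. Moreover, $\Omega_0\subset\Sigma$ and $B_{r_0}\subset\Omega_1$.

We argue by contradiction. Assume that, for every $\tau$, the problem
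\[\mathcal S_\tau=\min\{\mathcal E(u):u\in H^s_0(\Omega_\tau),\ \|u\|_q=1\}\]
has only one positive minimizer $u_\tau$. Symmetrization in $x$ shows that $u_\tau$ is radial and nonincreasing in $x$. Since $(1-o(1))\Omega_\tau\subset\Omega_{\tau'}\subset(1+o(1))\Omega_\tau$ as $\tau'\to\tau$, the value $\mathcal S_\tau$ is continuous in $\tau$. By compactness and uniqueness, so is $u_\tau\in L^q$. Below, constants do not depend on $\tau$ or $\delta$.

\begin{lem}\label{lem:decay}
Let $\eta=\delta\log(1/\delta)$. There is $r\in(1,2)$ such that, for small $\delta$, we have $\|u_\tau\|_2\le C$, $\mathcal S_\tau\ge c$ and
\begin{equation}\label{eq:decay}u_\tau(x,z)\le C(1+|x|)^{-m/r}+C\eta^\kappa.\end{equation}
The first term can be omitted for $\tau=0$, and the second for $\tau=1$.
\end{lem}
\begin{proof}
Take as a test function the first eigenfunction of $(-1,1)$, multiplied by a cutoff in $x$ at scale $R$. From $(|\xi|^2+\zeta^2)^s\le|\xi|^{2s}+|\zeta|^{2s}$ and H\"older's inequality,
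\[\mathcal S_\tau\le(\lambda_*+CR^{-2s})(CR^m)^{\delta/q}\le\lambda_*+C\eta.\]
Similarly $\mathcal S_1\le\lambda_*-c$, by the choice of $r_0$. Write $u=u_\tau$. The Poincar\'e inequality in a slab gives $\|u\|_2^2\le C\mathcal S_\tau\le C$.

Let $M=\max\{1,\|u\|_\infty\}$. Since $(-\Delta)^su=\mathcal S_\tau u^{1+\delta}$ in $\Omega_\tau$,
\begin{equation}\label{eq:sub}u\le e^{CM^\delta t}e^{-t(-\Delta)^s}u\qquad\text{for all }t>0.\end{equation}
Taking $t=M^{-\delta}$ gives $M\le CM^{\delta N/4s}$, so $M\le C$. It follows that $1\le M^\delta\|u\|_2^2\le C\mathcal S_\tau$. It also follows that $(-\Delta)^su\le(\lambda_*+C\eta)u$ in $\Omega_\tau$, where the term $C\eta$ can be omitted if $\tau=1$.

Let $\mathsf t$ be the exit time from $\Sigma$ of the process $W$ (Brownian motion if $s=1$), and let
\[h(x,z)=\E_{(x,z)}\big[e^{\lambda_*\mathsf t};\ W_{\mathsf t}\in K\big].\]
Dynkin's formula, stopped on leaving $\Sigma\cap\Omega_\tau$, gives $u\le e^{C\eta t}(T_tu+Mh)$ in $\Sigma$. With $t=1/\eta$, Lemma \ref{lem:slab} yields
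\begin{equation}\label{eq:uh}u\le Ch+C\eta^\kappa\qquad\text{in }\Sigma.\end{equation}
For $\tau=0$ the first term is absent, because $u=0$ outside $\Sigma$. For $\tau=1$ we let $t\to\infty$ instead, and the second term is absent.

By the Markov property, $h=\sum_{j\ge0}T_jh_0$, where $h_0$ is defined like $h$ with the additional condition $\mathsf t\le1$. Let $K'$ be the $1$-neighbourhood of $K$. The strong Markov property gives $h_0\le C\,\PP_{(x,z)}(W_2\in K')$, so $h_0\in L^1\cap L^\infty$. By Lemma \ref{lem:slab} and interpolation, $\|T_jh_0\|_r\le Cj^{-2\kappa(1-1/r)}$ for $j\geq1$. Since $\kappa>1$, we conclude that $h\in L^r(\Sigma)$ for some $r\in(1,2)$.

The function $\bar u(x)=\int_{-1}^1u\,dz$ is bounded, radial and nonincreasing. By \eqref{eq:uh}, $(\bar u-C\eta^\kappa)_+$ is bounded in $L^r$. Hence $\bar u$ satisfies \eqref{eq:decay}. Finally, \eqref{eq:sub} with $t=1$ gives $u\le C(1+|x|)^{-m-1}*\bar u+C(1+|x|)^{-m-1}$, and the last term is absent for $\tau=0$. This proves \eqref{eq:decay}.
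\end{proof}

\subsection{Proof of Theorem \ref{thm:nonunique}}
Let $\beta=\frac m2(\frac1r-\frac12)$. Fix $\vartheta\in(0,1)$ with $\vartheta<\beta(1-\vartheta)/\alpha$, and set
\[\rho=\delta^{-(1-\vartheta)/\alpha},\qquad A=\{\sqrt\rho<|x|<2\rho\}.\]
Then $\eta^\kappa\rho^{m/2}=\delta^{\vartheta\kappa}\log^\kappa(1/\delta)$. Since $\kappa>1$, Lemma \ref{lem:decay} gives, for some $\vartheta'>\vartheta$,
\begin{equation}\label{eq:neck}
\|u_\tau\|_{L^2(A)}+\rho^{-\beta}\le C\rho^{-\beta}+C\eta^\kappa\rho^{m/2}\le C\delta^{\vartheta'}.
\end{equation}
It also shows that, as $\delta\to0$, the integral $\int_{|x|<\rho}u_\tau^q$ tends to $0$ for $\tau=0$ and to $1$ for $\tau=1$. By continuity, it equals $\frac12$ for some $\tau$. We fix this $\tau$ and write $u=u_\tau$.

Choose nonnegative functions $\chi_1(x)$, $\chi_2(x)$ with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_j|\le C/\rho$, such that $\chi_1=1$ for $|x|\le\rho$ and $\chi_1=0$ for $|x|\ge2\rho$. For $s<1$,
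\[\mathcal R:=\sum_j\mathcal E(\chi_ju)-\mathcal E(u)=C_{N,s}\iint u(x,z)u(x',z')\frac{\sum_j(\chi_j(x)-\chi_j(x'))^2}{|(x,z)-(x',z')|^{N+2s}}.\]
The integral of this kernel over the fixed slab, in either variable, is at most $C\rho^{-\alpha}\log\rho$. By Schur's test, the pairs with one point in $A$ contribute at most $C\rho^{-\alpha}\log\rho\,\|u\|_{L^2(A)}$. In the other contributing pairs, one point has $|x|\le\sqrt\rho$ and the other has $|x'|\ge2\rho$. By the Cauchy-Schwarz inequality, they contribute at most $C\rho^{m/4}\rho^{-m/2-1-2s}\le C\rho^{-\alpha-\beta}$. For $s=1$ we simply have $\mathcal R\le C\rho^{-2}\|u\|^2_{L^2(A)}$. Since $\rho^{-\alpha}=\delta^{1-\vartheta}$, in all cases \eqref{eq:neck} gives $\mathcal R=o(\delta)$.

Let $m_j=\int\chi_j^qu^q$. The function $\chi_1^q+\chi_2^q$ is at least $2^{-\delta/2}$, and it equals $1$ outside $A$. By \eqref{eq:neck}, we have $m_j\to\frac12$ and $m_1+m_2\ge1-o(\delta)$. Using $\chi_1u$ and $\chi_2u$ as competitors,
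\[\mathcal S_\tau+o(\delta)=\sum_j\mathcal E(\chi_ju)\ge\mathcal S_\tau\sum_jm_j\,m_j^{-\delta/q}\ge\mathcal S_\tau\Big(1+\frac{\log2}2\,\delta-o(\delta)\Big).\]
As $\mathcal S_\tau\ge c$, this is impossible for small $\delta$. Hence some $\Omega_\tau$ has two distinct positive minimizers. Multiplying them by $\mathcal S_\tau^{1/(p-1)}$ gives two least-energy solutions. \qed

\section{Final remarks and open questions}\label{sec:final}

The solution in Theorem \ref{thm:unique} is necessarily the least-energy one. It therefore has Morse index one, and it inherits every symmetry of $\Omega$. Our argument is qualitative and does not show that it is nondegenerate.

The question of \cite{DP} remains open for non-integer exponents and for convex domains which are not centred. Both assumptions are essential to our method: $p+1$ is the degree of the tree, and symmetry is what removes the term $|\E\nabla F|^2$ in Lemma \ref{lem:cfm}. The condition $\lambda\ge0$ is needed for the convexity of $H_0$.

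In Theorem \ref{thm:nonunique} the domain depends on $p$, as it must by the uniqueness results for $p$ close to $1$ in \cite{DIS1,Lin}. The theorem includes $N=5$ for $s<\frac12$ and $N=4$ for $s<\frac14$. It leaves open the conjecture of \cite{DMIS} for $N\le\min\{5,3+4s\}$, in particular in the plane.

\end{document}
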